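\documentclass[10pt,oneside,a4paper]{article}
\usepackage{geometry,amssymb,amsmath,amsthm,mathrsfs,titlesec}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.2em}{}[.\hspace{0.4em}-- ]
\titleformat{\section}{\center\Large\bfseries}{\thesection.}{0.2em}{}[]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{itheo}{Theorem}
\renewcommand{\theitheo}{\Alph{itheo}}
\newtheorem{icoro}[itheo]{Corollary}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ecal}{\mathcal{E}}\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ucal}{\mathcal{U}}\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\hh}{\hat{h}}\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\trdeg}{trdeg}\DeclareMathOperator{\End}{End}
\title{Uniformity in isogeny orbits on elliptic surfaces}
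\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\paragraph{Abstract --}
We prove a uniform version of Pink's conjecture on isogeny orbits for curves in the Legendre family. A non-torsion multisection of degree $D$ meets the isogeny orbit of a subgroup of rank $r$ of a complex elliptic curve in at most $c(D,r)$ points. The bound does not depend on the elliptic curve, the subgroup, the coefficients of the multisection, or any field of definition. One ingredient is an isogeny estimate over number fields which is, on average, linear in the height.

\smallskip\noindent{\it 2020 Math. Subj. Classification:} 11G05, 11G18, 11G50, 14G40, 14K02.

\section*{Introduction}

For $\lambda\neq0,1$, let $E_\lambda$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$. An irreducible polynomial $F(\lambda,x)$ involving $x$ defines, up to sign and conjugation, a point of $E_\lambda$ over a finite extension of $\C(\lambda)$. We call $F$ \emph{admissible} if this point has infinite order. After a finite base change, every point of infinite order on a non-isotrivial elliptic curve over a complex function field arises in this way.

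Infinitely many fibres $E_\lambda$ are isogenous to a given elliptic curve $E_0$. The specialisations of our point at these fibres can all be carried to $E_0$, and one expects few linear relations among them. We prove the following.

\begin{itheo}\label{thA}
For all $D\geq1$ and $r\geq0$ there is an integer $c(D,r)$ with the following property. Let $F\in\C[\lambda,x]$ be admissible of degree at most $D$. Let $E_0$ be a complex elliptic curve, and $\Gamma\subset E_0(\C)$ a subgroup with $\dim_\Q\Gamma\otimes\Q\leq r$. Then $F$ has at most $c(D,r)$ zeros of the form
\[\big(\lambda,\,x(\varphi(\gamma))\big),\qquad \text{where } \gamma\in\Gamma \text{ and } \varphi:E_0\to E_\lambda\text{ is an isogeny}.\]
\end{itheo}

For instance, fix $\xi\neq0,1$ and take the points of abscissa $\xi$ on $m$ isogenous Legendre curves. The rank of the group that they generate tends to infinity with $m$, \emph{uniformly in $\xi$ and in the isogeny class}.

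The finiteness of the set in Theorem~\ref{thA} is a case of Pink's conjecture on generalised Hecke orbits \cite{Pink}. Finiteness results are due to Habegger \cite{Hab} for torsion points, to Gao \cite{Gao17} and Lin--Wang \cite{LW}, and to Dill \cite{Dill} for groups of finite rank over $\Qb$. These proofs use isogeny estimates for a fixed $E_0$, so their bounds depend on the height of $E_0$ and on a field of definition.

Theorem~\ref{thA} is to these results what the uniform Mordell--Lang theorem for curves, due to Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuh}, is to Faltings' theorem. That theorem treats curves inside one abelian variety, whereas ours concerns curves transverse to the fibres of a family. Bounds independent of the isogeny class were obtained by Freitag and Scanlon \cite{FS} in products of modular curves, in answer to questions of Mazur. Their method uses a derivation and applies to transcendental $j$-invariants only.

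\paragraph{}
The difficulty lies with algebraic $j$-invariants. Over a function field of characteristic $0$, Griffon and Pazuki \cite{GP} showed that the height is constant in an isogeny class, and that minimal isogenies have degree bounded in terms of the genus. Over a number field of degree $d$, we have instead the bound $\ll d^2(h+\log 2d)^2$ of Gaudron and R\'emond \cite{GR}, where $h$ is the height. It leaves room for large isogeny classes of small degree and huge height, to which point counting does not apply. To handle them, we show that the exponent of $h$ can be halved on average.

\begin{itheo}\label{thB}
Let $E_1,\dots,E_m$ be elliptic curves without CM over a number field of degree $d$, which are isogenous over $\Qb$. Let $N_{ik}$ be the least degree of an isogeny $E_i\to E_k$. For an absolute constant $c$, we have
\[\Big(\prod_{i,k}N_{ik}\Big)^{1/m^2}\leq c\,d^3\max\{1,h(j(E_1))\}.\]
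\end{itheo}

Here is the plan of the proof of Theorem~\ref{thA}. Suppose that there are many points, linked by isogenies of degree at most $N$. In section~\ref{s2} we treat points which move in a family. In section~\ref{s3} we bound the heights by a power of $N$, using a version with polynomial constants of the height inequalities in \cite{Hab,DGH}. In section~\ref{s4} we show by point counting that the field of definition has degree $N^{o(1)}$. This follows the method of Pila--Zannier as developed in \cite{MZ,BC,HP16}. Theorem~\ref{thB} is proved in section~\ref{s5}.

We then use an auxiliary curve of the isogeny class, chosen at random prime by prime, to find a place at which many of the fibres degenerate at very different rates (section~\ref{s7}). Section~\ref{s6} shows that this is incompatible with the linear relations. Playing degeneration against an isogeny estimate goes back to Bilu and Parent \cite{BiPa}; see also \cite{Papas} for recent progress on isogeny relations along a fixed curve.

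The constant $c(D,r)$ is not made effective, and we do not obtain the exponential dependence on $r$ known in the Mordell--Lang setting. Nor do we treat subvarieties of higher dimension. Curves in fibered powers are covered as follows.

\begin{icoro}\label{coC}
Let $C$ be an irreducible complex curve of degree at most $D$ in the $g$-th fibered power of the Legendre family, embedded in $\mathbb{A}^{2g+1}$. Assume that $C$ is neither contained in a fibre nor a torsion curve. For any elliptic curve $E_0$ and any subgroup $\Gamma\subset E_0^g(\C)$ of rank at most $r$, at most $D\,c(D,gr)$ points of $C$ lie in the union of the groups $\varphi(\Gamma)$, for $\varphi:E_0^g\to E_\lambda^g$ an isogeny.
\end{icoro}

\numberwithin{equation}{section}
\section{Preliminaries}\label{s1}

\subsection{Configurations}
From now on $D$ is fixed, admissible polynomials have degree at most $D$, and $n_D:=\binom{D+2}{2}$ is the number of their coefficients. We write $\Ecal$ for the total space of the Legendre family. Admissibility makes sense over any algebraically closed field $\Omega$ of characteristic $0$. It is a constructible condition over $\Q$, because there are only finitely many torsion curves of bounded degree.

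A \emph{configuration of size $m$} over $\Omega$ is a tuple of points $P_i=(x_i,y_i)\in E_{\lambda_i}(\Omega)$ such that the invariants $j_i=j(E_{\lambda_i})$ are distinct, and some admissible $F$ vanishes at all the $(\lambda_i,x_i)$. Configurations form a constructible subset $\Ucal_m\subset\Ecal^m$ defined over $\Q$. By B\'ezout's theorem, any $D^2+1$ of the points determine $F$ up to a scalar.

A configuration is \emph{isogenous} if there are isogenies $\varphi_i:E_{\lambda_i}\to E_{\lambda_1}$. Its \emph{rank} is then the dimension over $\End(E_{\lambda_1})\otimes\Q$ of the span of the $\varphi_i(P_i)$ in $E_{\lambda_1}(\Omega)\otimes\Q$. This does not depend on the $\varphi_i$ or on the numbering. It has \emph{level at most $N$} if any two of the curves are linked by an isogeny of degree at most $N$; we always take $N\geq2$.

\subsection{Heights and isogenies}
Let $h$ be the absolute Weil height and $\hh$ the N\'eron--Tate height, either on $\Qb$ or on $\overline{\C(\lambda)}$. There is an absolute constant $c_0\geq1$ with
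\begin{equation}\label{naive}
|2\hh(P)-h(x(P))|\leq c_0\,(h(\lambda)+1)\qquad\text{for } P\in E_\lambda.
\end{equation}
Let $j,j'$ be the invariants of isogenous curves, lying in a number field of degree $d$. Let $N(j,j')$ be the least degree of an isogeny between them. By \cite[Th\'eor\`eme 1.4]{GR} and \cite[Theorem 1.1]{Paz},
\begin{equation}\label{isog}
N(j,j')\ll d^2\,(h(j)+\log 2d)^2,\qquad |h(j)-h(j')|\leq 10+12\log N(j,j').
\end{equation}
If $j$ has CM by an order of discriminant $\delta$, then $|\delta|\ll d^3$ by Siegel's theorem, and $h(j)\ll|\delta|^{1/2}$.

Let $E$ be an elliptic curve over a number field $K$ of degree $d$. By \cite{David}, the order of the torsion of $E(K)$ and the inverse of the least non-zero height on $E(K)$ are at most a fixed power of $2d(1+h(j(E)))$. The box principle, as in \cite{Masser}, then gives the following.

\begin{lemm}\label{relations}
Linearly dependent points $Q_0,\dots,Q_k\in E(K)$ satisfy a non-trivial relation whose coefficients are at most $\big(2d\,(1+h(j(E)))\,(1+\max_i\hh(Q_i))\big)^{\kappa}$, where $\kappa$ depends only on $k$.
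\end{lemm}

\subsection{Tate's uniformisation}\label{ssTate}
Let $v$ be a place of $K$, of local degree $n_v$. We normalise $|.|_v$ to extend a standard absolute value of $\Q$, and let $\C_v$ be the completed algebraic closure of $K_v$. Define the \emph{depth} of $j\in K$ by $\delta_v(j)=\log^+|j|_v$ if $v$ is finite. If $v$ is Archimedean, put $\delta_v(j)=2\pi\,\mathrm{Im}\,\tau$, where $\tau$ is the corresponding point of the standard fundamental domain $\mathcal F$. Then
\begin{equation}\label{depth}
h(j)=\sum_v\frac{n_v}{d}\,\delta_v(j)+O(1).
\end{equation}
At a finite place, a non-zero depth is at least $(\log2)/d$.

If $\delta_v(j)>0$, the curve $E$ of invariant $j$ is isomorphic to $\C_v^\times/q^\Z$ with $-\log|q|_v=\delta_v(j)$ (see \cite[Chapter V]{Sil}). Let $E\to E'$ be a cyclic isogeny of degree $N$. Its kernel meets the group of roots of unity in $\mu_a$, for some divisor $a$ of $N$. The intermediate quotient $E/\mu_a$ has depth $a\,\delta_v(j)$. The isogeny is the map $w\mapsto w^a$ onto $\C_v^\times/q'^{\,\Z}$, where
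\begin{equation}\label{rate}
-\log|q'|_v=\frac{a^2}{N}\,\delta_v(j).
\end{equation}
This number is the depth of $E'$ if $v$ is finite, or if it is at least $2\pi$.

\section{Configurations over function fields}\label{s2}

Let $\Mcal$ be the field of meromorphic functions on a disc with coordinate $s$; the disc is replaced by a smaller one when needed. A \emph{configuration of functions} is a configuration with coordinates in $\Mcal$. Each $(E_{\lambda_i},P_i)$ is then isomorphic to $(\C/(\Z+\tau_i\Z),z_i)$ for holomorphic functions $\tau_i,z_i$.

\subsection{Functional transcendence}
We use three forms of the Ax--Schanuel theorem. The first two hold in any differential field of characteristic $0$ with algebraically closed field of constants $k$.

\begin{enumerate}
\item[(AS1)] \cite[Theorem 1.3]{PT}. Let $(\tau_i,j_i)$, $i\leq m$, satisfy the differential equation of the $j$-function. If the $j_i$ are non-constant and pairwise non-isogenous, then the $\tau_i$, $j_i$, $dj_i/d\tau_i$, $d^2j_i/d\tau_i^2$ generate a field of transcendence degree at least $3m+1$ over $k$.
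\item[(AS2)] \cite{Ax}, \cite[Theorem 3.8]{Kirby}. Let $P_i=(x_i,y_i)$, $i\leq m$, be points on elliptic curves defined over $k$, and $z_i'=x_i'/y_i$. If $(P_i)_i$ lies in no constant translate of a proper algebraic subgroup of the product, then $\trdeg_k k((z_i,P_i)_i)\geq m+1$.
\item[(AS3)] \cite[Theorem 1.1]{Gao20}. Let $\lambda\in\Mcal$ be non-constant. Let $Q_1,\dots,Q_m\in E_\lambda(\Mcal)$ be linearly independent, and uniformised by $\tau,z_1,\dots,z_m$. Then $\trdeg_\C\C(\tau,\lambda,(z_i,Q_i)_i)\geq m+2$.
\end{enumerate}

\subsection{Manin's map}
Let $P=(x,y)\in E_\lambda(\Mcal)$ with $\lambda'\neq0$. Apply the Picard--Fuchs operator $\lambda(1-\lambda)\frac{d^2}{d\lambda^2}+(1-2\lambda)\frac{d}{d\lambda}-\frac14$ to $\int^Pdx/y$, and call the result $\nu(P)$. Then $y\,\nu(P)$ is a universal polynomial in $dx/d\lambda$ and $d^2x/d\lambda^2$, with coefficients in $\Q(\lambda,x)$. So
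\[\Psi(P):=\frac{\nu(P)^2\,\lambda'^3}{\lambda(1-\lambda)}\]
makes sense in any differential field; we set $\Psi=0$ on points of order $2$. The Wronskian of the periods is a constant multiple of $1/(\lambda(1-\lambda))$, which gives
\begin{equation}\label{manin}
\Psi(P)=\mathrm{const}\cdot\Big(\frac{d^2z}{d\tau^2}\Big)^2\,\tau'^3
\end{equation}
with a non-zero constant. Hence $\Psi$ is the square of a group homomorphism, and $\Psi(\varphi(P))=\deg\varphi\cdot\Psi(P)$ for any isogeny $\varphi$. By Manin's theorem of the kernel \cite{Manin}, $\nu$ does not vanish on points of infinite order defined over $\overline{k(\lambda)}$, for any field of constants $k$.

\begin{lemm}\label{classes}
Consider a configuration of size $m$ over a differential field as in (AS1). Assume that the $j_i$ are non-constant and pairwise non-isogenous, and let the $\tau_i$ be as in (AS1). If the $\tau_i,\tau_i',\tau_i'',\Psi(P_i)$ generate a field of transcendence degree at most $T$ over $k$, then $m<T+3n_D$.
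\end{lemm}
\begin{proof}
Adjoin to that field the coefficients of $F$ and their first two derivatives. We obtain a field $k_1$ of transcendence degree at most $T+3n_D$.

Differentiating $F(\lambda_i,x_i)=0$ twice shows that $\Psi(P_i)$ is the value at $(\lambda_i,x_i;\lambda_i',\lambda_i'')$ of a rational function on $\{F=0\}\times\mathbb A^2$ defined over $k_1$. When $\lambda''=0$ and $\lambda'\to\infty$, the terms of $\nu$ involving derivatives of the coefficients of $F$ tend to $0$. The leading term of our function is therefore $\nu_0^2\lambda'^3/(\lambda(1-\lambda))$, where $\nu_0$ is Manin's map at the generic point of $F=0$, computed with $k_1$ as field of constants. Since $\nu_0\neq0$, the function is non-constant.

Its value $\Psi(P_i)$ lies in $k_1$, so $\lambda_i,\lambda_i',\lambda_i''$ are algebraically dependent over $k_1$. Now (AS1) gives $3m+1\leq 2m+T+3n_D$.
\end{proof}

\subsection{A uniform bound}
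The next statement is in the spirit of \cite{FS}.

\begin{prop}\label{generic}
For every $R$, a configuration of functions has size bounded in terms of $D$ and $R$ in each of the following cases:
\begin{enumerate}
\item[(a)] it is isogenous of rank at most $R$, and the $\lambda_i$ are non-constant;
\item[(b)] the $\lambda_i$ are constant, no $P_i$ is constant, and the $z_i'$ span a $\C$-vector space of dimension at most $R$.
\end{enumerate}
\end{prop}
\begin{proof}
Otherwise, take an ultraproduct of examples whose sizes tend to infinity. We obtain a differential field with algebraically closed constants $k$, an admissible $F$, and uncountably many points on $F=0$ with distinct $j$-invariants. Isogeny classes are countable. So for any $m$ we can choose $m$ of these points with pairwise non-isogenous $j_i$.

In case (a), the $\tau_i$ are images of $\tau_1$ under $\mathrm{GL}_2(k)$, and the $\Psi(P_i)$ are squares of elements of a $k$-vector space of dimension at most $R$. Lemma~\ref{classes} gives $m<R+3+3n_D$.

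In case (b), a proper abelian subvariety of $\prod E_{\lambda_i}$ projects to $0$ in some factor, so (AS2) applies. The $z_i$ can be taken in a $k$-vector space of dimension at most $R$, and the $P_i$ are algebraic over the field generated over $k$ by the coefficients of $F$. Hence $m+1\leq R+n_D$. In both cases we reach a contradiction for large $m$.
\end{proof}

\subsection{Rigidity}
Let $\Lambda$ be the algebraic closure of $\C(s)$ in $\Mcal$.

\begin{prop}\label{rigid}
Let $r\geq0$ and $m_*\geq1$. Consider a configuration of functions such that
\begin{equation}\label{param}
\tau_i=\frac{a_i\tau+b_i}{c_i\tau+d_i},\qquad (c_i\tau+d_i)\,z_i=\sum_{k=0}^r(\alpha_{ik}+\beta_{ik}\tau)\,\zeta_k,
\end{equation}
where $\zeta_0=1$, $\tau,\zeta_1,\dots,\zeta_r\in\Mcal$, the other coefficients lie in $\Lambda$, and $a_id_i\neq b_ic_i$. Assume that any $m_*$ rows of the matrix $(\alpha_{ik}+\beta_{ik}\tau)_{i,\,k\geq1}$ have rank $r$. If the size is large in terms of $D,r,m_*$, then the configuration is constant.
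\end{prop}
\begin{proof}
The $\tau_i$ and $z_i$ lie in the field $\Lambda(\tau,\zeta_1,\dots,\zeta_r)$, of transcendence degree at most $r+2$ over $\C$. With their first two derivatives, they generate a field of transcendence degree at most $3r+4$. By \eqref{manin} and Lemma~\ref{classes}, the non-constant $j_i$ fall into boundedly many isogeny classes. By (AS3), the points in one such class have rank at most $r+n_D$. By Proposition~\ref{generic}(a), the number of non-constant $\lambda_i$ is bounded.

By (AS2), the $z_i'$ with $\lambda_i$ constant span a $\C$-vector space of dimension at most $r+n_D+1$. By Proposition~\ref{generic}(b), all but boundedly many of the pairs $(\lambda_i,P_i)$ are therefore constant.

We may thus assume that more than $\max\{m_*,D^2\}$ of them are. Then $F$ can be taken with constant coefficients, and \eqref{param} shows that $\tau$ and the $\zeta_k$ lie in $\Lambda$. Hence all the $\tau_i,z_i$ lie in $\Lambda$. If some $\lambda_i$ were non-constant, $P_i$ would have infinite order and $\trdeg_\C\C(\tau_i,z_i,\lambda_i,P_i)\leq2$, against (AS3). So all the $\lambda_i$ are constant, and so are the $P_i$.
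\end{proof}

\section{A polynomial height bound}\label{s3}

In the next two lemmas $\Delta\geq2$, and $\kappa$ denotes exponents which depend only on $k$.

\subsection{Small points over $\C(\lambda)$}
We combine the Fourier averaging of \cite{HS,BaPe} with a tropical argument like Gubler's \cite{Gub}.

\begin{lemm}\label{bogomolov}
Let $S_1,\dots,S_k\in E_\lambda(\overline{\C(\lambda)})$ be linearly independent. Assume that a non-zero complex polynomial $R$ of degree at most $\Delta$ vanishes at $(\lambda,x(S_1),\dots,x(S_k))$. Then $\max_i\hh(S_i)\geq\Delta^{-\kappa}$.
\end{lemm}
\begin{proof}
Extend each valuation $v$ of $\C(\lambda)$ to the algebraic closure. For $v\in\{0,1,\infty\}$, Tate's uniformisation gives a homomorphism $t_v:w\mapsto v(w)/v(q)$ from $E_\lambda$ to $\R/\Z$, and $v(q)=2$. The local N\'eron function is at least $B_2\circ t_v$ at these places, and is non-negative elsewhere \cite[Chapter VI]{Sil}. Here $B_2(t)=\sum_{l\neq0}e^{2\pi ilt}/(2\pi^2l^2)$.

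Let $S$ be a point of infinite order with $n$ conjugates, and let $\mu(S)$ be the mean of $e^{2\pi it_0}$ over them. Summing $\hh(S'-S'')\leq4\hh(S)$ over pairs of distinct conjugates gives $|\mu(S)|^2\ll\hh(S)+1/n$. Moreover $\hh(S)\gg n^{-2}$ by the function field case of \cite{HS}. Hence
\begin{equation}\label{fourier}
|\mu(S)|\ll\hh(S)^{1/4}.
\end{equation}

Consider the image under $t_0$ of the uniform measure on the Galois orbit of $(S_1,\dots,S_k)$. If $0<t_0(S)<1/2$, then $x(S)$ has valuation $2t_0(S)$ at $0$. At a zero of $R$, viewed as a polynomial over $\C[\lambda]$, two terms have the same valuation. So the support of our measure meets $(0,1/2)^k$ inside at most $(\Delta+1)^{2k}$ hyperplanes, and it misses a cube of side $\gg\Delta^{-2k}$.

By the Erd\H{o}s--Tur\'an--Koksma inequality, there is a non-zero $a\in\Z^k$ with $|a|\leq\Delta^\kappa$ and $|\mu(\sum a_iS_i)|\geq\Delta^{-\kappa}$. We conclude by \eqref{fourier}.
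\end{proof}

\subsection{A height inequality}

\begin{lemm}\label{ineq}
Let $R\in\Qb[\lambda,X_1,\dots,X_k]$ be irreducible, of degree at most $\Delta$ and height at most $H\geq1$. Assume that at the generic zero of $R$, $\lambda$ is non-constant and the $X_i$ are the abscissas of independent points of $E_\lambda$. Then there is a polynomial $G$ prime to $R$, of degree at most $\Delta^\kappa$ and height at most $\Delta^\kappa H$, such that
\[h(\lambda)\leq\Delta^\kappa\Big(H+\sum_i\hh(S_i)\Big)\]
whenever $(\lambda,x(S_1),\dots,x(S_k))$ is an algebraic zero of $R$ and not of $G$.
\end{lemm}
\begin{proof}
Let $Y_i$ be the abscissa of $nS_i$, and $R_n$ the irreducible relation between $\lambda,Y_1,\dots,Y_k$ on $R=0$. Taking resultants with the multiplication formulas, we see that $R_n$ has degree at most $(n\Delta)^\kappa$ and height at most $(n\Delta)^\kappa H$. Let $p_0,\dots,p_k$ be its partial degrees. We may assume that $p_k=\max_{i\geq1}p_i$, which is positive.

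Embed the function field of $R=0$ in $\overline{\C(\lambda)}$ so that $Y_1,\dots,Y_{k-1}$ become constants. Then $h(Y_k)=p_0/p_k$. By \eqref{naive} and Lemma~\ref{bogomolov}, we have $n^2\Delta^{-\kappa}\ll1+p_0/p_k$. We can therefore fix $n\leq\Delta^\kappa$ such that $p_0\geq6k^2c_0\,p_k$.

Put $a=3kp_k$. The pairs $(A,B)$ of polynomials of degree $<p_0$ in $\lambda$ and $<a$ in each $Y_i$ form a space of dimension $2p_0a^k$. The polynomials $\lambda^{2p_0}A-B$, taken modulo $R_n$, lie in a space of dimension
\[3p_0a^k-2p_0\prod_{i\geq1}(a-p_i)\leq\tfrac53\,p_0a^k.\]
So $\lambda^{2p_0}A\equiv B$ for some non-zero pair, of height at most $\Delta^\kappa H$ by Cramer's rule. For degree reasons $A$ is non-zero and prime to $R_n$.

At a point where the $Y_i$ are finite and $A\neq0$, \eqref{naive} gives
\[2p_0\,h(\lambda)\leq p_0\,h(\lambda)+a\sum_i\Big(2n^2\hh(S_i)+c_0(h(\lambda)+1)\Big)+\Delta^\kappa H.\]
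Since $akc_0\leq p_0/2$, this is the desired bound. We take for $G$ the numerator of $A$, written in terms of the $X_i$, times the denominators of the $Y_i$.
\end{proof}

\subsection{The height of a configuration}

\begin{prop}\label{height}
Let $m$ be large in terms of $D$ and $r$. There is $\kappa=\kappa(D,r,m)$ such that any isogenous configuration over $\Qb$ of size $m$, rank at most $r$ and level at most $N$ satisfies $h(\lambda_i)\leq N^\kappa$ and $\hh(P_i)\leq N^\kappa$ for all $i$.
\end{prop}
\begin{proof}
Implied constants may depend on $m$. Let $\varphi_i:E_{\lambda_i}\to E_{\lambda_1}$ be cyclic of degree at most $N$, and $Q_i=\varphi_i(P_i)$. Consider $p=(P_i,Q_i)_i\in\Ecal^{2m}$ in the Segre embedding of $(\mathbb P^1\times\mathbb P^2)^{2m}$, and put $h_*=1+h(p)$.

We use the geometric and arithmetic B\'ezout theorems \cite{BGS}. We also use Zhang's inequalities \cite{Zhang}, by which $1+h(Z)/\deg Z$ is comparable to $1$ plus the essential minimum of the height on an irreducible variety $Z$.

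\emph{Step 1: a variety through $p$.} The pairs $(P,\varphi(P))$, with $\varphi:E_\lambda\to E_{\lambda'}$ cyclic of a given degree $n\leq N$, form a closed surface in $\Ecal^2$. Its degree is at most a power of $N$. Indeed, for a constant abscissa $x(P)$, the functions $\lambda'$ and $x(\varphi(P))$ have degree $\ll N^2$ over $\C(\lambda)$ and height $\ll N$, by \cite[Theorem A]{GP} and \eqref{naive}; and for fixed $\lambda$ there are $\ll N^2$ isogenies $\varphi$, each of degree $n$. By \eqref{naive} and \eqref{isog} this surface has a dense set of points of height $\ll N$, so its height is also at most a power of $N$.

Write $\Ucal_m$ as a finite union of locally closed sets, and take the closure of a piece containing $(P_i)_i$. Impose that each $Q_i$ lies above $\lambda_1$ and that $(P_i,Q_i)$ lies on the surface just described. A component through $p$ is a variety $Z_0$ of degree and height at most $N^{\kappa_0}$, where $\kappa_0=\kappa_0(D,m)$.

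For any irreducible $Z$ with $p\in Z\subset Z_0$, the generic point of $Z$ consists of an isogenous configuration and its images under isogenies. It is algebraic over $\lambda_1$ and the ratios of the coefficients of $F$, so $\dim Z\leq n_D$. We view it as a configuration of functions by embedding $\C(Z)$ in $\Mcal$.

\emph{Step 2: small sections.} For $n\in\Z^m$ put $S_n=\sum n_iQ_i$. The quadratic form $\hh(S_n(p))/h_*$ is $\ll|n|^2$ and has rank at most $2r$. Let $X\geq2$ and $e\geq1$. The form $|n|^2+X^{e+2}\hh(S_n(p))/h_*$ has determinant $\ll X^{2r(e+2)}$, and its successive minima are at least $1$. Put $k_0=r(e+2)$. By Minkowski's theorem there are $m-k_0$ independent vectors $n$ with
\[|n|\ll X,\qquad \hh(S_n(p))\ll\eta:=1+X^{-e}h_*.\]
We call these $S_n$ \emph{small}. Near $p$ they are given by polynomials of degree and height $\ll X^2$. We assume that $m$ is large in terms of $D$ and $k_0$.

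\emph{Step 3: cutting down.} Let $p\in Z\subset Z_0$ with $\dim Z>0$, $\deg Z\leq\Delta$ and $h(Z)\leq\Delta\eta$, where $\Delta\geq X^2$. We claim that some form of degree $\ll\Delta^{\kappa_1}$ and height $\ll\Delta^{\kappa_1}\eta$ vanishes at $p$ but not on $Z$. Here $\kappa_1$ \emph{depends only on $D$}.

Suppose first that $\lambda_1$ is constant on $Z$. Then $h(\lambda_1)\ll\Delta\eta$, and all the $\lambda_i$ are constant. At most $D^2$ of the $P_i$ are constant, since $\dim Z>0$. By Proposition~\ref{generic}(b), the $Q_i$ generate a group of rank $>k_0$ modulo constant points. So some small $S$ is non-constant on $Z$. The point $S(p)$ has Weil height $\ll\Delta\eta$ by \eqref{naive}, and we use one of the equations expressing $S=S(p)$.

Suppose now that $\lambda_1$ is non-constant. By Proposition~\ref{generic}(a), the $Q_i$ have rank at least $k_0+n_D$. So there are $n_D$ small sections which are linearly independent on $Z$. Among them choose a minimal set $S_1,\dots,S_k$ such that $\lambda_1,x(S_1),\dots,x(S_k)$ are algebraically dependent, and let $R$ be the irreducible relation.

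The degree of $R$ is $\ll\Delta^{\kappa_1}$ by B\'ezout. Its height is $\ll\Delta^{\kappa_1}\eta$ by Cramer's rule, since $Z$ has a dense set of points of height $\ll\Delta\eta$. Let $G$ be given by Lemma~\ref{ineq}. If some $S_i(p)$ is zero, we use the equation $S_i=0$. Otherwise, if $G$ vanishes at $p$, we use $G$. In the remaining case Lemma~\ref{ineq} bounds $h(\lambda_1(p))$, and we use the equation $\lambda_1=\lambda_1(p)$. After increasing $\kappa_1$, this proves the claim.

\emph{Step 4.} Take $X=CN^{\kappa_0}$, and apply Step 3 at most $n_D$ times, starting from $Z_0$. We reach $Z=\{p\}$, so that $h_*\ll X^{\kappa_2}\eta$ for an integer $\kappa_2$ depending only on $D$. We may thus choose $e=\kappa_2+1$ at the outset. Then $h_*\ll X^{\kappa_2}+h_*/X$, and the result follows for $C$ large.
\end{proof}

\section{The degree of a configuration}\label{s4}

\begin{prop}\label{degree}
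Let $m$ be large in terms of $D,r,m_*$, and let $\varepsilon>0$. Consider an isogenous configuration over $\Qb$ of size $m$, rank $r$ and level at most $N$, in which any $m_*$ points have rank $r$. Its coordinates generate a field of degree $d\leq C N^\varepsilon$, where $C=C(D,r,m_*,m,\varepsilon)$.
\end{prop}
\begin{proof}
Let $\mathscr Z$ be the set of pairs $(\mathbf a,\mathbf P)$, where $\mathbf a=(a_i,b_i,c_i,d_i,\alpha_{ik},\beta_{ik})$ is a real vector with $a_id_i>b_ic_i$ and $\mathbf P\in\Ucal_m(\C)$, for which there are complex numbers $\tau,\zeta_1,\dots,\zeta_r$ such that:
\begin{itemize}
\item the $\tau_i$ defined by \eqref{param} lie in $\mathcal F$, and $z_i$ lies in the fundamental parallelogram of $\Z+\tau_i\Z$;
\item the pair $(\tau_i,z_i)$ uniformises $(E_{\lambda_i},P_i)$;
\item any $m_*$ rows of $(\alpha_{ik}+\beta_{ik}\tau)_{i,\,k\geq1}$ have rank $r$.
\end{itemize}
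This set is definable in $\R_{\mathrm{an,exp}}$ by \cite{PS}.

Each of the $d$ conjugates $\mathbf P$ of our configuration lifts to $\mathscr Z$, as follows. Take $\tau=\tau_1$. An isogeny $\varphi_i:E_{\lambda_i}\to E_{\lambda_1}$ of degree at most $N$ is given by $z\mapsto(c_i\tau+d_i)z$, for an integral matrix with entries $\ll N^{10}$ which maps $\tau$ to $\tau_i$ \cite[Lemma 5.2]{HP12}. Choose $r$ of the $\varphi_i(P_i)$ which form a basis of their span. Let the $\zeta_k$ be the corresponding numbers $(c_i\tau+d_i)z_i$.

The ring $\End(E_{\lambda_1})$ is $\Z$, or $\Z+A\tau\Z$ with $A\ll d^3$. All the points and isogenies are defined over a field of degree $\ll d$. By Proposition~\ref{height} and Lemma~\ref{relations}, \eqref{param} holds with rational $\alpha_{ik},\beta_{ik}$, and all numerators and denominators in $\mathbf a$ are at most $T=(Nd)^{\kappa}$. Here $\kappa$ depends only on $D,r,m$.

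Suppose that $d>C'T^{\varepsilon'}$, with $C'$ large in terms of $\mathscr Z$ and $\varepsilon'$. By the counting theorem \cite[Corollary 7.2]{HP16}, $\mathscr Z$ contains a definable real analytic path along which $\mathbf a$ is semi-algebraic and $\mathbf P$ is non-constant. On a subinterval we can choose $\tau$ and the $\zeta_k$ analytically, and extend all these functions to a disc. As $\Ucal_m$ is constructible, we obtain a non-constant configuration of functions. This contradicts Proposition~\ref{rigid}.

Hence $d\leq C'(Nd)^{\kappa\varepsilon'}$, and it suffices to take $\varepsilon'$ small.
\end{proof}

\section{An isogeny estimate on average}\label{s5}

Let $K$ be a number field of degree $d$, and let $j_0\in K$ be the invariant of a curve without CM. We write $I(K)$ for the set of invariants in $K$ which are isogenous to $j_0$. It is finite by \eqref{isog}, and $\rho(j,j'):=\log N(j,j')$ is a distance on it.

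\subsection{The shape of an isogeny class}
The isogeny class of $j_0$ is the restricted product, over all primes $\ell$, of the trees of homothety classes of lattices in the rational $\ell$-adic Tate module. Let $\Xcal_\ell$ be the subtree fixed by the absolute Galois group of $K$. Since there is no CM, we have $I(K)=\prod_\ell\Xcal_\ell$. Moreover $\rho=\sum_\ell\rho_\ell$, where $\rho_\ell$ is $\log\ell$ times the distance in $\Xcal_\ell$.

\begin{lemm}\label{tube}
The tree $\Xcal_\ell$ is the set of all vertices within some distance $b_\ell$ of a segment, called its \emph{core}. We have $\ell^{b_\ell}\ll d^2$.
\end{lemm}
\begin{proof}
Write a longest segment of $\Xcal_\ell$ as $L_k=\Z_\ell e_1+\ell^k\Z_\ell e_2$, for $0\leq k\leq l$. Let $b$ be the largest distance from a vertex of $\Xcal_\ell$ to this segment, attained above $L_k$. Then $b\leq k\leq l-b$.

At $L_k$, three cyclic subgroups of order $\ell^b$ with trivial pairwise intersections are stable. So Galois acts by scalars on $L_k/\ell^bL_k$. In the basis $e_1,e_2$ its matrices thus have diagonal entries congruent modulo $\ell^b$, and lower left entry divisible by $\ell^l$. The action is therefore scalar modulo $\ell^b$ on each of $L_b,\dots,L_{l-b}$. So $\Xcal_\ell$ contains all vertices within distance $b$ of this shorter segment. It contains no others, by the maximality of $l$ and $b$.

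Put $n=\ell^b$, and let $E$ be a curve in $I(K)$ with scalar action on $E[n]$. It has good or split multiplicative reduction over an $\ell$-adic field $K'\supset K$ of absolute ramification index $e\ll d$. In the ordinary and multiplicative cases, inertia acts trivially on a cyclic quotient of $E[n]$ of order $n$. It then acts trivially on $E[n]$, hence on $\mu_n$, and $e\geq n/2$.

In the supersingular case, the $n^2-1$ non-zero $n$-torsion points of the formal group have valuations adding up to $b$, where $\ell$ has valuation $1$. Each has valuation at least $1/(en)$, because $[K'(E[n]):K']\leq n$. Hence $n^2-1\leq ben$. In all cases $n\ll d^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thB}}
Let $a_\ell$ be the length of the core of $\Xcal_\ell$. The diameter of $I(K)$ is $L=\sum_\ell(a_\ell+2b_\ell)\log\ell$. Put $M=\prod_\ell\ell^{b_\ell}$. As in Plotkin's bound for codes, an edge of a core separates at most half of the ordered pairs of curves. Hence
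\[\frac1{m^2}\sum_{i,k}\log N_{ik}\leq\sum_\ell\Big(\frac{a_\ell}2+2b_\ell\Big)\log\ell=\frac L2+\log M.\]
Let $h=\max\{1,h(j)\}$, for any $j\in I(K)$. The two inequalities \eqref{isog} imply that $e^{L/2}\ll dh\log2d$, and that all heights in $I(K)$ are $\ll h\log2d$. We have to show that $e^{L/2}M\ll d^3h$.

Suppose that the elements of $I(K)$ are algebraic integers. Choose $j\in I(K)$ with all its components on the cores. By \eqref{depth}, $\delta_v(j)\gg\max\{1,h(j)\}$ at some Archimedean place $v$. The quotient by $\mu_M$ lies in $I(K)$ and has depth $M\delta_v(j)$. By \eqref{depth} again, $M\ll d\log2d$, which suffices.

Otherwise, let $v$ be a finite place at which the depths are positive, and choose $j\in I(K)$ of maximal depth. The quotients of the corresponding curve by the $\mu_\ell$ do not lie in $I(K)$. So the $\ell$-component of $j$ is at distance exactly $b_\ell$ from the core, and some vertex of $\Xcal_\ell$ is at distance at least $a_\ell/2+2b_\ell$ from it. This gives $j'\in I(K)$ with $N(j,j')\geq e^{L/2}M$.

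By maximality of the depth, $a=1$ in \eqref{rate}. Hence
\[e^{L/2}M\leq\frac{\delta_v(j)}{\delta_v(j')}\ll d^2h\log2d,\]
which completes the proof. \qed

\section{Configurations near a cusp}\label{s6}

In this section $v$ is any place. Implied constants depend only on $D$ unless stated otherwise; in particular they do not depend on $v$.

\subsection{Functions on annuli}
Call an analytic function $g$ on an annulus in $\C_v$ \emph{monomial-like} if $|g(u)|\asymp A|u|^k$, for some $A>0$ and some $k$ in a finite set of rationals depending only on $D$. Put $\dd=u\,d/du$. To \emph{shrink} an annulus means to move both ends inwards by a bounded amount in $\log|u|$.

\begin{lemm}\label{integrate}
Let $g=\sum g_nu^n$ be analytic on a sufficiently long annulus, with $|\dd g|\asymp A|u|^k$ monomial-like. Then $k$ is a non-zero integer and, after shrinking, $|g-g_0|\asymp A|u|^k$.
\end{lemm}
\begin{proof}
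At logarithmic distance at least $T$ from the ends, Cauchy's inequalities give $|ng_nu^n|\ll A|u|^ke^{-T|n-k|}$. A non-zero integer $n$ satisfies $|n|_v\geq1/|n|$. So for $T$ large, the terms of index $n\neq k$ are negligible compared with $A|u|^k$, both in $\dd g$ and in $g-g_0$. The term of index $k$ must then be present in $\dd g$, and it dominates both series.
\end{proof}

\subsection{Separated rates of degeneration}

\begin{prop}\label{local}
There is $m=m(D,r)$ such that, for all $\theta,\kappa>0$ and all $N$ large in terms of $D,r,\theta,\kappa$, no configuration of size $m$ over $\Qb\subset\C_v$ has the following properties.
\begin{enumerate}
\item[(i)] We have $E_{\lambda_i}\simeq\C_v^\times/q_i^\Z$, and the numbers $\delta_i=-\log|q_i|$ satisfy $\delta_1\geq N^\theta$, $\delta_{i+1}\geq\delta_i+N^\theta$ and $\delta_m\leq N^\kappa$.
\item[(ii)] There are isogenies $\varphi_i$ of degree at most $N$ from these curves to a curve $\C_v^\times/q_*^\Z$, given by $w\mapsto w^{a_i}$ with $1\leq a_i\leq N$.
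\item[(iii)] Any $r+1$ of the $\varphi_i(P_i)$ satisfy a non-trivial relation with integer coefficients at most $N^\kappa$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: a common annulus.} Consider the curve in $\Ecal$ defined by $F=0$ as a cover of bounded degree of the $j$-line. Near $j=\infty$ use the coordinate $q$, and put $\delta=-\log|q|$.

Over an annulus without branch points, the cover splits after shrinking and adjoining $u=q^{1/e}$, for some $e=e(D)$. This is clear over $\C$. At a finite place it is L\"utkebohmert's theorem \cite[Theorem 2.2]{Lut}; see also \cite{Ram}. The shrinking is uniform in $v$, because none is needed when the residue characteristic exceeds the degree: the cover is then tame \cite[\S6.3]{Ber}. After doubling $e$ and shrinking, $E_\lambda$ is isomorphic to the Tate curve on each branch.

Let $g$ be a non-zero function on the cover which satisfies an equation of bounded degree over $\C_v[j]$. At each point two terms of this equation have comparable size. So, unless $\delta$ is near one of boundedly many values, $\log|g|$ is within $O(1)$ of one of boundedly many affine functions of $\delta$. Away from their crossings, $g$ is monomial-like on each branch, by connectedness.

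We apply this to $\Psi$, computed for the derivation $d/dj$; it is non-zero by Manin's theorem. We also apply it to the abscissa in each of the six Legendre models of $E_\lambda$. On each branch we work with a model in which $\lambda$ is close to $0$.

Let $w\in\C_v^\times/q^\Z$ be the point given by a branch, and $t=\log|w|/\log|q|\in\R/\Z$. The series for the coordinates of the Tate curve give
\[\delta\cdot\mathrm{dist}(t,\Z)=\min\big\{\max\{0,-\log|x|\},\,\delta/2\big\}+O(1).\]
As $x$ is monomial-like, $\mathrm{dist}(t,\Z)$ is a monotone function of $\delta$ up to $O(1/\delta)$. Cutting each annulus once more, we may assume that $t$ stays away from $0$, or stays away from $1/2$.

We have made boundedly many cuts. For $m$ large, (i) thus provides $4(r+1)$ of our points on a single branch, at parameters $u_i$ whose logarithmic distance to the ends is $\gg N^\theta$.

\emph{Step 2: the logarithm of the section.} On this branch we can write
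\begin{equation}\label{logw}
\log w=\beta\log q+f(u),\qquad \beta\in\tfrac1e\Z,
\end{equation}
with $f$ analytic on the annulus, for a lift of $w$ such that $|t|\leq1$.

Indeed, over $\C$, going round the annulus changes $\log w$ by an element of $2\pi i\Z+\Z\log q$. The second component vanishes, since $t$ omits a value. At a finite place the annulus is simply connected as a Berkovich space, so $w$ lifts to a unit. After shrinking, this unit is $cu^{e\beta}$ times a function close to $1$. We then use Iwasawa's logarithm, and read $2\pi i$ as $0$ below.

The identity \eqref{manin} is an identity between the series defining the Tate curve, so it holds at every place. It shows that $(\dd^2f)^2$ is a non-zero constant times $\Psi\cdot(\dd j)^3$. Hence $\dd^2f$ is monomial-like. Applying Lemma~\ref{integrate} twice gives $|f-f_0|\asymp A|u|^k$ with $k\neq0$, where $f_0$ is the constant term of $f$.

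Put $\epsilon_i=f(u_i)-f_0$. By (i), these numbers are non-zero, and \emph{any two of them differ in size by a factor $\gg\exp(N^\theta/e)$.}

\emph{Step 3: linear algebra.} Here $N^{O(1)}$ denotes a bound which may depend on $r$ and $\kappa$. Averaging $\log|w|$ over circles and using $|t|\leq1$, we get $|\beta|\leq N^{O(1)}$. Over $\C$, choose $f_0$, $\log q_i$ and $\log q_*$ with bounded imaginary parts. The real part of $f$ is at most $N^{O(1)}$ on an annulus around each circle $|u|=|u_i|$, and so $|\log w_i|\leq N^{O(1)}$.

By (ii), each $\log q_i$ is a rational combination of $\log q_*$ and $2\pi i$, with numerators and denominators at most $N^{O(1)}$. A relation as in (iii) reads
\[\sum_in_ia_i\log w_i=n'\log q_*+2\pi i\,n'',\qquad |n'|,|n''|\leq N^{O(1)}.\]
By \eqref{logw}, it expresses $\sum n_ia_i\epsilon_i$ as a combination of the same kind of the three numbers $f_0$, $\log q_*$, $2\pi i$.

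Split our points into four groups of $r+1$, and eliminate these three numbers. We obtain a non-trivial relation among the $\epsilon_i$ with integer coefficients at most $N^{O(1)}$. Its non-zero coefficients have $v$-adic size between $N^{-O(1)}$ and $N^{O(1)}$. For $N$ large, Step 2 shows that one term dominates the sum of the others, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thA}}\label{s7}

\subsection{Reductions}
At most $6D$ zeros of $F$ have a given $j$-invariant. It is therefore enough to bound the size of isogenous configurations of rank at most $r$ over $\C$. We may work over $\Qb$: a general specialisation preserves membership in $\Ucal_m$, the isogenies and the linear relations.

We argue by induction on $r$. There is thus an $m_*$ such that every isogenous configuration of size $m_*$ has rank at least $r$; for $r=0$ take $m_*=1$. Fix a size $m_0$ for which Propositions~\ref{height} and~\ref{degree} hold, and let $\kappa\geq1$ be the exponent in the former. Let $m$ be as in Proposition~\ref{local}, and put
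\[\omega_i=\frac{2i}{m(m+1)}\quad(0\leq i\leq m),\qquad\theta=\frac{\omega_1}{24\kappa}.\]

Assume that the sizes are unbounded. A ball of given radius in an isogeny class has bounded cardinality. So, for any fixed size, there is a sequence of configurations of that size and of rank $r$ in which all the degrees $N(j_i,j_k)$, $i\neq k$, tend to infinity. We fix a size which is large in terms of $m_0,m,\theta$. Asymptotic notation refers to this sequence.

Let $K$ be the field generated by the configuration, and $d$ its degree. Proposition~\ref{degree}, applied to subsets of size $m_0$, gives $\log d=o(\max\log N(j_i,j_k))$. In the CM case, \eqref{isog} would bound these degrees by a power of $2d$. So we may assume that there is no CM.

Let $L\to\infty$ be the diameter of $I(K)$, and put $h=h(j_1)$. By \eqref{isog} and Proposition~\ref{height},
\begin{equation}\label{scales}
d=e^{o(L)},\qquad e^{L/2-o(L)}\leq h\ll e^{\kappa L},\qquad\hh(P_i)\leq e^{\kappa L},
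\end{equation}
and all heights in $I(K)$ are $(1+o(1))h$. Proposition~\ref{height} also shows that any $m_0$ of the $j_i$ have diameter at least $L/(3\kappa)$.

\subsection{A random curve in the isogeny class}
At most $\theta^{-3}$ of the trees $\Xcal_\ell$ have $\rho_\ell$-diameter greater than $\theta^3L$. By Lemma~\ref{tube}, each lies within $o(L)$ of a segment of length at most $L$. So each is covered by $O(\theta^{-3})$ sets of diameter at most $\theta^3L$.

By the box principle and Ramsey's theorem, we can keep at least $\max\{m_0,m+1,1/\theta\}$ of the points so that, for some $\rho_0\leq L$,
\[\rho_\ell(j_i,j_k)\leq\theta^3L\ \text{ for all }\ell,\qquad\rho_0-\theta L\leq\rho(j_i,j_k)\leq\rho_0\qquad(i\neq k).\]
Then $\rho_0\geq L/(3\kappa)$, that is, $\omega_1\rho_0\geq8\theta L$. Theorem~\ref{thB} gives
\begin{equation}\label{plotkin}
\log h\geq\rho_0-3\theta L.
\end{equation}

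Number $m+1$ of these points as $j_0,\dots,j_m$. Define a random element $j_*\in I(K)=\prod\Xcal_\ell$ as follows: independently for each $\ell$, its $\ell$-component is that of $j_i$ with probability $\omega_i$.

The mean of $\rho(j_*,j_i)$ is within $\theta L$ of $(1-\omega_i)\rho_0$, and its variance is at most $\theta^3L^2$. Since $(m+1)\theta<1$, Chebyshev's inequality shows that we can fix $j_*$ with
\begin{equation}\label{random}
\big|\rho(j_*,j_i)-(1-\omega_i)\rho_0\big|\leq2\theta L\qquad(0\leq i\leq m).
\end{equation}

\subsection{Choice of a place}
Let $E_*$ be a curve over $K$ of invariant $j_*$. Give each place $v$ the weight $n_v\delta_v(j_*)/d$; the total weight is $(1+o(1))h$. For $v$ of positive weight, let $a_{v,i}$ be the integer attached in \S\ref{ssTate} to the cyclic isogeny $E_*\to E_{\lambda_i}$.

Fix $i$ and a divisor $a$ of $N(j_*,j_i)$. The quotient of $E_*$ by the subgroup of order $a$ of the kernel lies in $I(K)$. It has depth $a\,\delta_v(j_*)$ at each place with $a_{v,i}=a$. By \eqref{depth}, these places have weight $\ll h/a$.

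There are $e^{o(L)}$ divisors. So the places where some $a_{v,i}$ exceeds $e^{\theta L}$ have weight $o(h)$. The Archimedean places with $\delta_v(j_*)<h/4$ have weight at most $h/4$. Let $v$ be a place of positive weight outside these two sets. We claim that
\[\log\delta_v(j_*)\geq\rho_0-5\theta L.\]
If $v$ is Archimedean, this follows from \eqref{plotkin}. If $v$ is finite, it follows from $\delta_v(j_0)\geq(\log2)/d$, together with \eqref{rate} and \eqref{random} for $i=0$.

Put $\delta_i=\delta_v(j_*)\,a_{v,i}^2/N(j_*,j_i)$. By \eqref{random},
\[\log\delta_1\geq\omega_1\rho_0-7\theta L\geq\theta L,\qquad\log\delta_{i+1}-\log\delta_i\geq\omega_1\rho_0-6\theta L\geq2\theta L.\]
For $i\geq1$, $\delta_i$ is thus the depth of $j_i$, and $\delta_i\ll dh$.

The points $P_1,\dots,P_m$ therefore satisfy condition (i) of Proposition~\ref{local}, with $N=e^L$ and a larger exponent $\kappa$. The duals of the isogenies $E_*\to E_{\lambda_i}$ satisfy (ii). They are defined over an extension of $K$ of bounded degree, so (iii) follows from Lemma~\ref{relations} and \eqref{scales}. This contradiction proves Theorem~\ref{thA}. \qed

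\subsection{Proof of Corollary~\ref{coC}}
One of the $g$ coordinates of the generic point of $C$ has infinite order. The corresponding projection of $C$ to the $(\lambda,x)$-plane has an admissible equation of degree at most $D$.

Let $\Gamma'\subset E_0(\C)$ be the sum of the $g$ projections of $\Gamma$. The coordinates of a point of $\varphi(\Gamma)$ are carried by any isogeny $E_\lambda\to E_0$ into the $\End(E_0)$-span of $\Gamma'$. The configurations which arise thus have rank at most $gr$, and the bound $c(D,gr)$ just proved applies to them. Finally, $C$ has at most $D$ points above each $\lambda$. \qed

\end{document}
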